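\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cco}{\overline{\operatorname{co}}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}

\title{The nonlinear ergodic theorem holds in every uniformly convex Banach space and fails in CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be a nonexpansive self-map, with a fixed point, of a closed convex subset of a uniformly convex Banach space. We prove that the Ces\`aro means of every orbit converge weakly to a fixed point. So do the Krasnoselski--Mann and Ishikawa iterations, under the usual conditions on their parameters. Since the work of Bruck and Reich in 1979, these conclusions have been known only under an additional hypothesis on the space: a Fr\'echet differentiable norm, Opial's condition, or the Kadec--Klee property of the dual. Our proof needs none of these. It also covers almost-orbits of amenable semigroups of asymptotically nonexpansive maps, and the proximal point algorithm. In the opposite direction, we construct a nonexpansive map of a complete CAT(0) space with a bounded orbit whose barycentric means do not converge weakly. This answers the corresponding open question for Hadamard spaces.
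\end{abstract}

\section{Introduction}

Leu\c stean \cite{Leu} studied nonexpansive iterations in a class of uniformly convex geodesic spaces whose two models are uniformly convex Banach spaces and CAT(0) spaces. He showed that uniform convexity alone gives fixed points and effective rates for the asymptotic regularity $d(x_n,Tx_n)\to0$ of the Krasnoselski--Mann and Ishikawa iterations. Asymptotic regularity is the first half of the classical convergence proofs. This paper concerns the second half: \emph{does uniform convexity alone force the iterates, or the ergodic averages of an orbit, to converge weakly?}

\subsection*{Previous results}

Let $C$ be a closed convex subset of a uniformly convex Banach space $X$, and let $T:C\to C$ be nonexpansive with a fixed point.

Baillon \cite{Bai} proved that if $X$ is a Hilbert space, then $\frac1n\sum_{i<n}T^ix$ converges weakly to a fixed point. Bruck \cite{Br79} and Reich \cite{Rei} extended this to uniformly convex spaces \emph{with Fr\'echet differentiable norm}. Under the same hypothesis, Reich \cite{Rei} proved weak convergence of the Krasnoselski--Mann iteration. Differentiability can be replaced by \emph{Opial's condition} \cite{Opi,Hir}. Under either hypothesis, the Ishikawa iteration was treated by Tan and Xu \cite{TX93}, and for a larger set of parameters by Suzuki and Takahashi \cite{ST}. Garc\'\i a Falset, Kaczor, Kuczumow and Reich \cite{GKKR,KKR} weakened differentiability to the \emph{Kadec--Klee property of $X^*$}. There are extensions to asymptotically nonexpansive maps and to semigroups \cite{TX92,LST,KKR,Miy}, again under such additional hypotheses.

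With uniform convexity alone, it was known that all weak cluster points of the Ces\`aro means are fixed points (Bruck \cite{Br81}; see \cite{FK} for a quantitative form). To my knowledge, it has remained open whether there is only one cluster point, even for the iteration $x_{n+1}=\frac12(x_n+Tx_n)$. Asymptotic centers do not decide this, because without Opial's condition they need not coincide with weak limits.

In a complete CAT(0) space (a Hadamard space), Ces\`aro means are replaced by barycenters, also called Karcher means. Liimatainen \cite{Lii} showed that their weak cluster points are fixed points. Khatibzadeh and Pouladi proved convergence in locally compact spaces \cite{KP1} and under the geometric condition $(\overline{Q_4})$ \cite{KP2}. The general case is stated as an open problem in \cite[Section 4]{KP1}.

\subsection*{New results}

All Banach spaces are real, $\N=\{0,1,\dots\}$, and $\wto$ denotes weak convergence.

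\begin{main}\label{A}
Let $C$ be a closed convex subset of a uniformly convex Banach space, let $T:C\to C$ be nonexpansive with a fixed point, and let $x\in C$. Then $\bigcap_n\cco\{T^kx:k\ge n\}$ contains exactly one fixed point $p$ of $T$, and
\[
\frac1n\sum_{i=0}^{n-1}T^{k+i}x\wto p\qquad(n\to\infty),\quad\text{uniformly in }k\in\N .
\]
Moreover, $T^nx\wto p$ if and only if $T^{n+1}x-T^nx\wto0$.
\end{main}

Theorem \ref{semigroup} extends this to almost-orbits of amenable semigroups that are only asymptotically nonexpansive in the intermediate sense.

\begin{main}\label{B}
Let $C$ be a closed convex subset of a uniformly convex Banach space, and let $T_n:C\to C$ $(n\in\N)$ be nonexpansive. Let $(x_n)$ be a bounded sequence in $C$ such that
\[
\sum_n\|x_{n+1}-T_nx_n\|<\infty
\qquad\text{and}\qquad
\lim_n\|T_kx_n-x_n\|=0\ \text{ for each }k .
\]
Then $(x_n)$ converges weakly to a common fixed point of the maps $T_k$.
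\end{main}

In particular, in every uniformly convex Banach space the iteration $x_{n+1}=(1-\lambda_n)x_n+\lambda_nTx_n$ converges weakly whenever $T$ has a fixed point and $\sum\lambda_n(1-\lambda_n)=\infty$. Corollaries \ref{ishikawa} and \ref{prox} give the results for the Ishikawa iteration and the proximal point algorithm.

A bounded sequence in a Hadamard space \emph{converges weakly}, or $\Delta$-converges, to $z$ if $z$ is the asymptotic center of each of its subsequences; see \cite{Bac}.

\begin{main}\label{C}
There are a Hadamard space $H$, a nonexpansive map $T:H\to H$ with a fixed point, and $x\in H$ such that the barycenters
\[
\sigma_n=\operatorname*{argmin}_{z\in H}\ \frac1n\sum_{i=0}^{n-1}d(z,T^ix)^2
\]
do not converge weakly, although the orbit $(T^nx)$ itself does.
\end{main}

Thus the ergodic theorem is true in one of the two model classes of \cite{Leu} and false in the other.

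\subsection*{The idea}

Bruck and Reich show that $\|tx_n+(1-t)q-p\|$ converges for fixed points $p,q$, and then differentiate at $t=0$. This is where smoothness enters. In the generality in which that argument is usually stated, its conclusion is false without an additional hypothesis (Example \ref{ex1}).

We do not differentiate. Let $p$ and $q$ be two candidate limits. Take $N$ independent samples from the far tail of the sequence, using a finitely additive distribution with barycenter $p$. By a law of large numbers, their average is close to $p$ in norm. We show that the samples can be replaced by $q$, one at a time, without increasing the expected distance from the average to $p$. After $N$ replacements the average is $q$. Hence $q=p$.

The replacement argument in Section \ref{principle} is the new step. Its ingredients are classical: Bruck's almost-affinity inequality \cite{Br81}, a dyadic averaging argument in the style of Kakutani \cite{Kak}, and the use of invariant means in nonlinear ergodic theory, as in \cite{LST}. We prove the versions that we need.

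\section{Three lemmas}\label{lemmas}

In Sections \ref{lemmas}--\ref{iterations}, $X$ is a uniformly convex Banach space. We use its reflexivity and the following standard form of uniform convexity \cite[Theorem 2]{Xu}. For $R,\eps>0$ there is $\delta>0$ such that
\begin{equation}\label{U}
\|(1-t)u+tv\|^2\le(1-t)\|u\|^2+t\|v\|^2-t(1-t)\delta
\end{equation}
whenever $\|u\|,\|v\|\le R$, $\|u-v\|\ge\eps$ and $t\in[0,1]$.

Fix a nonempty bounded closed convex set $D\subseteq X$. The \emph{excess} of a map $S:D\to X$ is
\[
e(S)=\sup_{y,z\in D}\big(\|Sy-Sz\|-\|y-z\|\big)\ge0 .
\]
In this section and the next, all maps $S$ have finite excess, and hence bounded range. Put
\[
\ell_S(y,z)=\|y-z\|-\|Sy-Sz\|+e(S)\ge0 .
\]
A reader interested only in Theorems \ref{A} and \ref{B} may take $e(S)=0$ throughout. For a tuple $z=(z_1,\dots,z_N)$ we write $\bar z=\frac1N\sum z_i$ and $\overline{Sz}=\frac1N\sum Sz_i$.

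\begin{lemma}[after Bruck \cite{Br81}]\label{affine}
For $N\ge1$ and $\eps>0$ there is $K$ such that, for all $S:D\to X$ and $z\in D^N$,
\[
\|S\bar z-\overline{Sz}\|\le\eps+K\Big(e(S)+\sum_{i<j}\ell_S(z_i,z_j)\Big).
\]
\end{lemma}

\begin{proof}
We claim that, along any sequence of maps and $N$-tuples for which the bracket tends to $0$, the left side tends to $0$. Given the claim, there is $\eta>0$ such that the left side is at most $\eps$ when the bracket is less than $\eta$. The left side never exceeds $\operatorname{diam}D+e(S)$, so $K=1+\operatorname{diam}D/\eta$ works.

We suppress the sequence index. First fix $t\in(0,1)$, and suppose that $e(S)\to0$ and $\ell_S(y,y')\to0$. Put
\[
w=(1-t)y+ty',\qquad r=\|y-y'\|,\qquad u=\frac{Sw-Sy}{t},\qquad v=\frac{Sy'-Sw}{1-t}.
\]
Then $\|u\|,\|v\|\le r+o(1)$ and $\|tu+(1-t)v\|=\|Sy'-Sy\|=r+o(1)$. By \eqref{U}, $u-v\to0$. Therefore
\begin{equation}\label{two}
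Sw-(1-t)Sy-tSy'=t(1-t)(u-v)\to0 .
\end{equation}

We prove the claim by induction on $N$. The case $N=1$ is trivial. For $N\ge2$ let $t=1/N$ and $w_i=(1-t)z_i+tz_N$ for $i<N$. By \eqref{two},
\[
Sw_i=(1-t)Sz_i+tSz_N+o(1).
\]
Hence $\|Sw_i-Sw_j\|=(1-t)\|z_i-z_j\|+o(1)=\|w_i-w_j\|+o(1)$. So the induction hypothesis applies to $(w_1,\dots,w_{N-1})$, whose average is $\bar z$. It gives
$S\bar z=\frac1{N-1}\sum_{i<N}Sw_i+o(1)=\overline{Sz}+o(1)$.
\end{proof}

A \emph{mean} on a set is a positive linear functional $m$ on the space of all bounded real functions on that set, with $m(1)=1$. Fix a mean $m$ on $D$. We write $m(f)$ or $m_yf(y)$, restricting $f$ to $D$ if necessary. By reflexivity, $m$ has a \emph{barycenter} $p\in X$, defined by
\[
\varphi(p)=m(\varphi)\qquad(\varphi\in X^*).
\]
By separation, $p\in D$. Define a mean $m^N$ on $D^N$ by
\[
m^NF=m_{y_1}m_{y_2}\cdots m_{y_N}F(y_1,\dots,y_N),
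\]
with $y_N$ innermost; $m^0$ does nothing. Fubini's theorem is not available for means, and \emph{we never change the order of the variables}. We only delete variables on which a function does not depend.

\begin{lemma}\label{LLN}
The numbers $a_N=m^N\|\bar y-p\|$ satisfy $\inf_Na_N=0$.
\end{lemma}

\begin{proof}
Let $b_N=m^N\|\bar y-p\|^2$. On $D^{2N}$ put
\[
u=\frac1N\sum_{i\le N}y_i-p,\qquad v=\frac1N\sum_{i>N}y_i-p .
\]
For fixed $y_1,\dots,y_N$, choose $\varphi\in X^*$ with $\|\varphi\|\le1$ and $\varphi(u)=\|u\|$. The mean of $\varphi(v)$ over the remaining, inner, variables is $0$. So the mean of $\|u-v\|$ over those variables is at least $\|u\|$. Thus $a_N\le m^{2N}\|u-v\|$.

By \eqref{U}, for each $\eps>0$ there is $K$, independent of $N$, with
\[
\|u-v\|\le\eps+K\Big(\tfrac12\|u\|^2+\tfrac12\|v\|^2-\big\|\tfrac{u+v}2\big\|^2\Big).
\]
The bracket is nonnegative and has mean $b_N-b_{2N}$. Hence $b_{2N}\le b_N$ and $a_N\le\eps+K(b_N-b_{2N})$. The sequence $(b_{2^j})$ converges, so $\limsup_ja_{2^j}\le\eps$.
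\end{proof}

We say that $S:D\to X$ \emph{preserves} $m$ if $m(f\circ S)=m(f)$ for every Lipschitz function $f:X\to\R$.

\begin{lemma}\label{fixed}
\begin{enumerate}
\item[(a)] If $S$ preserves $m$ and $F:X^N\to\R$ is Lipschitz, then
\[
m^NF(Sy_1,\dots,Sy_N)=m^NF(y_1,\dots,y_N).
\]
In particular, $m^N\ell_S(y_i,y_j)=e(S)$ for $i<j$.
\item[(b)] For each $\eps>0$ there is $K$ such that $\|Sp-p\|\le\eps+Ke(S)$ for every $S$ that preserves $m$. In particular, a nonexpansive map that preserves $m$ fixes $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $F'(v_1,\dots,v_{N-1})=m_yF(v_1,\dots,v_{N-1},y)$ is Lipschitz on $X^{N-1}$. Since $S$ preserves $m$, we have $m_{y_N}F(Sy_1,\dots,Sy_N)=F'(Sy_1,\dots,Sy_{N-1})$. Now use induction.

(b) Choose $N$ with $a_N\le\eps/3$. Let $K_0$ be the constant of Lemma \ref{affine} for $N$ and $\eps/3$. For $y\in D^N$,
\[
\|Sp-p\|\le\|Sp-S\bar y\|+\|S\bar y-\overline{Sy}\|+\|\overline{Sy}-p\|.
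\]
Apply $m^N$ and use (a). The three terms have means at most
\[
a_N+e(S),\qquad \frac\eps3+K_0\Big(1+\binom N2\Big)e(S),\qquad a_N ,
\]
respectively.
\end{proof}

\section{The uniqueness principle}\label{principle}

\begin{theorem}\label{unique}
Let $(x_\alpha)$ be a net in $D$, let $m$ be a mean on $D$ with barycenter $p$, and let $\cS$ be a family of maps $D\to X$ of finite excess. Suppose that
\begin{enumerate}
\item[(H1)] $m(f)\le\limsup_\alpha f(x_\alpha)$ for every Lipschitz $f:X\to\R$;
\item[(H2)] every $S\in\cS$ preserves $m$;
\item[(H3)] $\displaystyle\lim_\alpha\ \limsup_\beta\ \inf_{S\in\cS}\big(\|Sx_\alpha-x_\beta\|+e(S)\big)=0$.
\end{enumerate}
Then $p$ belongs to $\cK=\bigcap_\alpha\cco\{x_\beta:\beta\ge\alpha\}$, and every common fixed point of $\cS$ in $\cK$ equals $p$.
\end{theorem}

\begin{proof}
Applying (H1) to linear functionals and using separation gives $p\in\cK$. Let $q\in\cK$ be fixed by every $S\in\cS$.

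\medskip\noindent\emph{Step 1: a convergence test.}
Let $f:X\to\R$ be Lipschitz, let $\eps,L\ge0$, and suppose that
\[
f(Sz)\le f(z)+\eps+Le(S)\qquad(S\in\cS,\ z\in D).
\]
Then $f(x_\beta)\le f(x_\alpha)+\eps+Le(S)+\operatorname{Lip}(f)\|Sx_\alpha-x_\beta\|$. Take the infimum over $S$, then $\limsup_\beta$, then $\liminf_\alpha$. By (H3),
\[
\limsup_\alpha f(x_\alpha)\le\liminf_\alpha f(x_\alpha)+\eps .
\]

\medskip\noindent\emph{Step 2: a Lyapunov function.}
For $z\in X$ let
\[
V(z)=\|z-q\|+m_y\|z-y\|.
\]
This function is Lipschitz. For $S\in\cS$ and $z\in D$, (H2) and $Sq=q$ give $V(Sz)=\|Sz-Sq\|+m_y\|Sz-Sy\|$. Hence
\begin{equation}\label{V}
V(z)-V(Sz)+2e(S)=\ell_S(z,q)+m_y\ell_S(z,y)\ge0 .
\end{equation}
By Step 1 with $\eps=0$, the net $V(x_\alpha)$ converges.

\medskip\noindent\emph{Step 3: more convergent quantities.}
Fix $N\ge1$ and $0\le k<N$. Define a convex Lipschitz function on $X$ by
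\[
\Phi_k(z)=m^k\Big\|\frac{z+y_1+\dots+y_k+(N-1-k)q}{N}-p\Big\|.
\]
We show that $\Phi_k(x_\alpha)$ converges.

Let $\eps>0$, $S\in\cS$ and $z\in D$. Consider the tuple $w=(z,y_1,\dots,y_k,q,\dots,q)\in D^N$. By Lemmas \ref{affine} and \ref{fixed}(b), there is $K_1$, independent of $S$ and $w$, such that
\begin{align}
\|\overline{Sw}-p\|&\le\|\overline{Sw}-S\bar w\|+\|S\bar w-Sp\|+\|Sp-p\|\notag\\
&\le\|\bar w-p\|+2\eps+K_1\Big(e(S)+\sum_{i<j}\ell_S(w_i,w_j)\Big).\label{pointwise}
\end{align}
Apply $m^k$ in the variables $y_1,\dots,y_k$. By Lemma \ref{fixed}(a) and $Sq=q$, the left side has mean $\Phi_k(Sz)$. The term $\|\bar w-p\|$ has mean $\Phi_k(z)$. There are two kinds of terms $\ell_S(w_i,w_j)$.
\begin{itemize}
\item For pairs $(y_i,y_j)$, $(y_i,q)$ and $(q,q)$, the mean is $e(S)$, by Lemma \ref{fixed}(a) and $Sq=q$.
\item For pairs $(z,y_i)$ and $(z,q)$, the mean is at most $V(z)-V(Sz)+2e(S)$, by \eqref{V}.
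\end{itemize}
So each term in the bracket of \eqref{pointwise} has mean at most $V(z)-V(Sz)+3e(S)$. With $K_2=K_1\big(1+\binom N2\big)$ we obtain
\[
(\Phi_k+K_2V)(Sz)\le(\Phi_k+K_2V)(z)+2\eps+3K_2e(S).
\]
Apply Step 1 to $\Phi_k+K_2V$. Since $V(x_\alpha)$ converges, we get
\[
\limsup_\alpha\Phi_k(x_\alpha)\le\liminf_\alpha\Phi_k(x_\alpha)+2\eps .
\]
As $\eps$ was arbitrary, $\Phi_k(x_\alpha)$ converges.

\medskip\noindent\emph{Step 4: replacement.}
By (H1) applied to $\pm\Phi_k$, the limit of $\Phi_k(x_\alpha)$ is $m(\Phi_k)$. For each $\eps>0$, the closed convex set $\{\Phi_k\le m(\Phi_k)+\eps\}$ therefore contains a tail of the net, and hence contains $q$. Thus
\begin{equation}\label{replace}
\Phi_k(q)\le m(\Phi_k).
\end{equation}
For $0\le k\le N$ let
\[
c_k=m^k\Big\|\frac{y_1+\dots+y_k+(N-k)q}{N}-p\Big\|.
\]
For $k<N$ we have $\Phi_k(q)=c_k$. Also $m(\Phi_k)=c_{k+1}$, as one sees by renaming $(z,y_1,\dots,y_k)$ as $(y_1,\dots,y_{k+1})$, which keeps the order of the variables. So \eqref{replace} says that
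\[
\|q-p\|=c_0\le c_1\le\dots\le c_N=a_N .
\]
This holds for every $N$. By Lemma \ref{LLN}, $q=p$.
\end{proof}

\section{Ergodic theorems}

Let $G$ be a semigroup with identity that is \emph{amenable}. This means that it carries an \emph{invariant mean}, that is, a mean $\mu$ with
\[
\mu_th(st)=\mu_th(ts)=\mu(h)\qquad\text{for all }s\in G\text{ and all bounded }h .
\]
Every commutative semigroup is amenable, by the Markov--Kakutani theorem. Write $t\ge s$ if $t\in Gs$. Right invariance gives $\mu(1_{Gs})=1$. So any two of the sets $Gs$ meet, $G$ is directed by $\ge$, and
\begin{equation}\label{tail}
\mu(h)\le\limsup_th(t)\qquad\text{for all bounded }h .
\end{equation}
For $(\N,+)$ and $([0,\infty),+)$, this is the usual order.

Let $C\subseteq X$ be closed and convex, and let $T_s:C\to C$ $(s\in G)$ be continuous maps with $T_{st}=T_sT_t$. We call $(T_s)$ \emph{asymptotically nonexpansive in the intermediate sense} if
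\[
\lim_s\ \sup_{y,z\in B}\big(\|T_sy-T_sz\|-\|y-z\|\big)=0
\]
for every nonempty bounded $B\subseteq C$. This holds if the $T_s$ are nonexpansive, or more generally if $\limsup_s\operatorname{Lip}(T_s)\le1$. An \emph{almost-orbit} is a map $u:G\to C$ such that
\[
\omega(t):=\sup_s\|u(st)-T_su(t)\|\to0 .
\]
Every orbit $u(t)=T_tx$ is an almost-orbit, with $\omega=0$.

\begin{theorem}\label{semigroup}
Let $(T_s)$ be asymptotically nonexpansive in the intermediate sense, and let $u$ be a bounded almost-orbit. Then $\bigcap_s\cco\{u(t):t\ge s\}$ contains exactly one common fixed point $p$ of the maps $T_s$. Moreover, $\mu(\varphi\circ u)=\varphi(p)$ for every invariant mean $\mu$ on $G$ and every $\varphi\in X^*$.
\end{theorem}

\begin{proof}
Let $D=\cco\,u(G)$. Fix an invariant mean $\mu$, put $m(f)=\mu(f\circ u)$, and let $p$ be the barycenter of $m$. Let $\cS$ consist of those restrictions $T_s|_D$ that have finite excess. We check the hypotheses of Theorem \ref{unique} for the net $u$.

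(H1) follows from \eqref{tail}.

For (H2), let $T_s|_D\in\cS$ and let $f$ be Lipschitz. The function $t\mapsto f(T_su(t))-f(u(st))$ is bounded and tends to $0$, so it has mean $0$. Hence $m(f\circ T_s)=\mu_tf(u(st))=m(f)$.

For (H3), fix $t\in G$ and $\eps>0$. Choose $s_0$ with $e(T_s|_D)\le\eps$ for all $s\ge s_0$. Every $t'\ge s_0t$ has the form $st$ with $s\ge s_0$, and then
\[
\|T_su(t)-u(t')\|+e(T_s|_D)\le\omega(t)+\eps .
\]
So the upper limit in (H3) is at most $\omega(t)$, which tends to $0$.

By Lemma \ref{fixed}(b), $T_sp\to p$. For $r\in G$ we have $rs\ge s$, so continuity gives $T_rp=\lim_sT_{rs}p=p$. By Theorem \ref{unique}, $p$ is the unique common fixed point in the stated intersection. In particular, $p$ does not depend on $\mu$.
\end{proof}

The passage from invariant means to averages follows Lorentz \cite{Lor}.

\begin{corollary}\label{averages}
Keep the hypotheses of Theorem \ref{semigroup}.
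\begin{enumerate}
\item[(a)] If $G=\N$, then $\frac1n\sum_{i<n}u(k+i)\wto p$ as $n\to\infty$, uniformly in $k$. Also, $u(k)\wto p$ if and only if $u(k+1)-u(k)\wto0$.
\item[(b)] If $G=[0,\infty)$ and $u$ is strongly measurable, then $\frac1t\int_0^tu(k+s)\,ds\wto p$ as $t\to\infty$, uniformly in $k\ge0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Fix a free ultrafilter $\mathcal U$ on $\N$.

(a) Write $A_{n,k}$ for the average. If the first assertion fails, there are $\varphi\in X^*$, $\eps>0$, $n_j\to\infty$ and $k_j$ with $\varphi(A_{n_j,k_j}-p)\ge\eps$. Then
\[
\mu(h)=\lim_{j\to\mathcal U}\frac1{n_j}\sum_{i<n_j}h(k_j+i)
\]
is an invariant mean with $\mu(\varphi\circ u)\ge\varphi(p)+\eps$. This contradicts Theorem \ref{semigroup}.

If $u(k+1)-u(k)\wto0$, then $u(k)-A_{n,k}\wto0$ as $k\to\infty$, for each $n$. Hence
\[
\limsup_k|\varphi(u(k)-p)|\le\sup_k|\varphi(A_{n,k}-p)|,
\]
and the right side tends to $0$ as $n\to\infty$. The converse is trivial.

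(b) Given $t_j\to\infty$ and $k_j\ge0$, the functional $\mu_0(h)=\lim_{j\to\mathcal U}t_j^{-1}\int_0^{t_j}h(k_j+s)\,ds$ is translation invariant on bounded measurable functions. Extend it by Hahn--Banach to a mean $\mu_1$ on $G$, and let $\nu$ be any invariant mean. Then $\mu(h)=\nu_s\,\mu_1(h(s+\cdot))$ is an invariant mean extending $\mu_0$. Now argue as in (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The orbit is bounded because $T$ has a fixed point. Apply Theorem \ref{semigroup} and Corollary \ref{averages}(a) to $T_n=T^n$ and $u(n)=T^nx$.
\end{proof}

\section{Weak convergence of iterations}\label{iterations}

\begin{proof}[Proof of Theorem \ref{B}]
Let $D=\cco\{x_n:n\in\N\}$. Let $\cS$ consist of the restrictions to $D$ of the nonexpansive maps $S_{n,j}=T_{j-1}\cdots T_n$, for $n<j$. Induction on $j$ gives
\begin{align}
\|S_{n,j}x_n-x_j\|&\le\sum_{k=n}^{j-1}\|T_kx_k-x_{k+1}\|,\label{b1}\\
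\|S_{n,j}x_i-x_i\|&\le\sum_{k=n}^{j-1}\|T_kx_i-x_i\|\longrightarrow0\qquad(i\to\infty).\label{b2}
\end{align}
Suppose that a subsequence $(x_{n_i})$ converges weakly to $p$. For a free ultrafilter $\mathcal U$, the mean $m(f)=\lim_{i\to\mathcal U}f(x_{n_i})$ has barycenter $p$ and satisfies (H1). Conditions (H2) and (H3) follow from \eqref{b2} and \eqref{b1}, respectively. By Lemma \ref{fixed}(b), $p$ is fixed by every $S_{n,j}$, and in particular by $T_k=S_{k,k+1}$.

Any other weak subsequential limit $q$ is a common fixed point for the same reason. It lies in $\bigcap_n\cco\{x_k:k\ge n\}$, so $q=p$ by Theorem \ref{unique}. Since $X$ is reflexive, $x_n\wto p$.
\end{proof}

The parameter conditions in the next result are those of Suzuki and Takahashi \cite{ST}, who assume Opial's condition or a Fr\'echet differentiable norm. They include the conditions of \cite{TX93,Leu}. The case $s_n=0$ is the Krasnoselski--Mann iteration.

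\begin{corollary}\label{ishikawa}
Let $C\subseteq X$ be closed and convex, and let $T:C\to C$ be nonexpansive with a fixed point. Let $\lambda_n,s_n\in[0,1]$ satisfy
\[
\limsup_ns_n<1,\qquad\sum_n\lambda_n(1-\lambda_n+s_n)=\infty .
\]
Then, for every $x_0\in C$, the Ishikawa iteration
\[
y_n=(1-s_n)x_n+s_nTx_n,\qquad x_{n+1}=(1-\lambda_n)x_n+\lambda_nTy_n
\]
converges weakly to a fixed point of $T$.
\end{corollary}

\begin{proof}
The maps $T_nx=(1-\lambda_n)x+\lambda_nT((1-s_n)x+s_nTx)$ are nonexpansive, and $\|T_nx-x\|\le2\|Tx-x\|$. Let $z$ be a fixed point of $T$. Then $\|x_n-z\|$ is nonincreasing. It suffices to prove that $r_n=\|x_n-Tx_n\|\to0$. Indeed, Theorem \ref{B} then gives $x_n\wto p$. Moreover $T$ preserves the mean $f\mapsto\lim_{\mathcal U}f(x_n)$, so $Tp=p$ by Lemma \ref{fixed}(b).

The point $w=(1-\lambda_n)x_n+\lambda_nTx_n$ satisfies
\[
\|w-Tw\|\le\|w-Tx_n\|+\|x_n-w\|=r_n,\qquad \|x_{n+1}-w\|\le\lambda_ns_nr_n .
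\]
Since $I-T$ is $2$-Lipschitz,
\begin{equation}\label{growth}
r_{n+1}\le(1+2\lambda_ns_n)r_n .
\end{equation}
Choose $c\in(0,1)$ and $n_0$ with $s_n\le1-c$ for $n\ge n_0$. Fix $\eps>0$ and let $E=\{n\ge n_0:r_n\ge\eps\}$. For $n\in E$ we have $\|x_n-Ty_n\|\ge(1-s_n)r_n\ge c\eps$. By \eqref{U} there is $\delta>0$ such that, for all $n\in E$,
\begin{align*}
\|y_n-z\|^2&\le\|x_n-z\|^2-cs_n\delta,\\
\|x_{n+1}-z\|^2&\le(1-\lambda_n)\|x_n-z\|^2+\lambda_n\|y_n-z\|^2-\lambda_n(1-\lambda_n)\delta\\
&\le\|x_n-z\|^2-c\delta\lambda_n(1-\lambda_n+s_n).
\end{align*}
Thus $\sum_{n\in E}\lambda_n(1-\lambda_n+s_n)<\infty$. In particular, $\N\setminus E$ is infinite. For large $n\in E$, let $j$ be the last index before $n$ that is not in $E$. Then $j\to\infty$ with $n$, and \eqref{growth} gives
\[
r_n\le3\eps\exp\Big(2\sum_{i\in E,\ i>j}\lambda_is_i\Big).
\]
Hence $\limsup_nr_n\le3\eps$.
\end{proof}

Recall that $A\subseteq X\times X$ is \emph{$m$-accretive} if, for every $\tau>0$, the resolvent $J_\tau=(I+\tau A)^{-1}$ is a nonexpansive map defined on all of $X$. The fixed points of $J_\tau$ are the zeros of $A$.

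\begin{corollary}\label{prox}
Let $A$ be $m$-accretive with a zero, and let $\tau_n>0$ satisfy $\limsup_n\tau_n>0$. Then every sequence $x_{n+1}=J_{\tau_n}x_n$ converges weakly to a zero of $A$.
\end{corollary}

\begin{proof}
Put $v_n=(x_n-x_{n+1})/\tau_n\in Ax_{n+1}$. For every $\tau>0$ we have $x_{n+1}=J_\tau(x_{n+1}+\tau v_n)$, and so
\begin{equation}\label{res}
\|J_\tau x_{n+1}-x_{n+1}\|\le\tau\|v_n\|.
\end{equation}
Taking $\tau=\tau_{n+1}$ shows that $\|v_n\|$ is nonincreasing. Let $z$ be a zero of $A$. Then $\|x_n-z\|$ is nonincreasing. The same identity with $\tau=\tau_n/2$ gives $\|x_{n+1}-z\|\le\|\frac12(x_n+x_{n+1})-z\|$. By \eqref{U}, $x_n-x_{n+1}\to0$. Since $\limsup\tau_n>0$, it follows that $v_n\to0$. By \eqref{res}, Theorem \ref{B} applies.
\end{proof}

\section{Two examples in Banach spaces}

Write $|\cdot|$ for the norm of $\ell_2$ and $(e_n)_{n\in\N}$ for its standard basis.

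The classical argument \cite{Rei} proves the following statement. Suppose that $X$ is uniformly convex with Fr\'echet differentiable norm, the maps $T_n$ are nonexpansive, and $x_{n+1}=T_nx_n$. Then $\bigcap_n\cco\{x_k:k\ge n\}$ contains at most one common fixed point of the $T_n$. The first example shows that this statement is false for general uniformly convex spaces, even for linear maps. Consequently (H2) cannot be omitted from Theorem \ref{unique}.

\begin{example}\label{ex1}
Let $\kappa_n=(-1)^n$. On $\R\times\ell_2$ put
\[
\|(a,u)\|^2=|u|^2+\sup_n\big(|a-\kappa_nu_n|+|u_n|\big)^2 .
\]
This norm is the supremum of the Hilbert norms $\big(|u|^2+(a-\kappa_nu_n\pm u_n)^2\big)^{1/2}$. Each of them is within a factor $3$ of $(a^2+|u|^2)^{1/2}$. The parallelogram law therefore gives
\[
\big\|\tfrac{x+y}2\big\|^2\le\tfrac12\|x\|^2+\tfrac12\|y\|^2-\tfrac1{81}\big\|\tfrac{x-y}2\big\|^2,
\]
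so the space is uniformly convex.

Let $z=(1,0)$ and $x_n=(\kappa_n,e_n)$. Then $\|bz+tx_n\|^2=t^2+(|b|+|t|)^2$ for all $b,t\in\R$ and all $n$. Hence
\[
T_n(a,u)=(a-\kappa_nu_n)z+u_nx_{n+1}
\]
is a linear contraction with $T_nz=z$ and $T_nx_n=x_{n+1}$. The sequence $(x_n)$ has the two weak cluster points $\pm z$, and both are common fixed points.

This space satisfies none of the previously used hypotheses. Opial's condition fails because $x_{2n}\wto z$ while $\|x_{2n}-z\|^2=5>2=\|x_{2n}\|^2$. The functionals $(a,u)\mapsto a+2u_{2n+1}$ have norm one. They converge weakly, but not in norm, to the norm-one functional $(a,u)\mapsto a$. So the dual lacks the Kadec--Klee property. All these functionals take the value $1$ at the unit vector $z$, so the norm is not differentiable at $z$. Theorems \ref{A} and \ref{B} nevertheless hold in this space.
\end{example}

The second example shows that uniform smoothness cannot replace uniform convexity in Theorem \ref{A}.

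\begin{example}
Give $\R\times\ell_2$ the norm whose unit ball is the Minkowski sum
\[
\{(a,u):\max(|a|,|u|)\le1\}+\{(a,u):a^2+|u|^2\le1\}.
\]
The dual norm is $|a|+|u|+(a^2+|u|^2)^{1/2}$. It is uniformly convex, being the sum of a Hilbert norm and an equivalent norm. So the space is uniformly smooth. We have $\|(a,u)\|\ge|u|/2$, with equality when $|a|\le|u|/2$.

Let $E\subseteq\N$ have no asymptotic density, and let $U$ be the right shift on $\ell_2$. Define
\[
T(a,u)=\Big(\tfrac12\sup_{n\in E}|u_n|,\ Uu\Big).
\]
Then $T0=0$ and $\|T(a,u)-T(b,v)\|=|u-v|/2\le\|(a,u)-(b,v)\|$. But $T^{n+1}(0,e_0)=(\frac12 1_E(n),e_{n+1})$, so the Ces\`aro means of this orbit do not converge weakly.
\end{example}

\section{The counterexample in a Hadamard space}

We now prove Theorem \ref{C}. Put $c(t)=\cos(\min\{t,\pi\})$ for $t\ge0$. The Euclidean cone $\Cone(Y)$ over a metric space $Y$ is $[0,\infty)\times Y$, with $\{0\}\times Y$ collapsed to a point called the apex. Its metric is given by
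\[
d([\rho,y],[\rho',y'])^2=\rho^2+\rho'^2-2\rho\rho'\,c(d(y,y')).
\]
Since $c$ is nonincreasing, a nonexpansive map $\psi$ of $Y$ induces a nonexpansive map $[\rho,y]\mapsto[\rho,\psi y]$ of the cone. We use three standard facts.
\begin{itemize}
\item The cone over a complete CAT(1) space is a Hadamard space (Berestovskii), and every CAT(0) space is CAT(1) \cite[I.5.9, II.1.12, II.3.14]{BH}.
\item A compactly supported probability measure $\nu$ on a Hadamard space has a unique barycenter $b(\nu)$, the minimizer of $z\mapsto\int d(z,y)^2\,d\nu(y)$. It satisfies $d(b(\nu),b(\nu'))\le W_1(\nu,\nu')$, where $W_1$ is the Wasserstein distance \cite[Proposition 4.3, Theorem 6.3]{Stu}.
\item A bounded sequence $(z_k)$ in a Hadamard space has a unique asymptotic center, the minimizer of $w\mapsto\limsup_kd(w,z_k)$; see \cite[Proposition 3.3]{Leu}.
\end{itemize}

\paragraph{The space.}
Let $H=\Cone(\Cone(\R))$. This is a Hadamard space. Write its points as $[\rho,r,\theta]=[\rho,[r,\theta]]$. The maps $R_\tau[\rho,r,\theta]=[\rho,r,\theta+\tau]$ are isometries. The curve
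\[
\xi(\theta)=[1,\pi/2,\theta]
\]
is $\frac\pi2$-Lipschitz and lies at distance $1$ from the apex. Let $\nu$ be the image under $\xi$ of Lebesgue measure on $[0,1]$.

\begin{lemma}\label{center}
Let $z=[\rho,r,\theta]$ with $r\le\pi/2$. If $\tau_k\to\infty$ and $d(z_k,R_{\tau_k}z)\to0$, then the asymptotic center of $(z_k)$ is $[\rho\cos r,0,0]$.
\end{lemma}

\begin{proof}
Let $w=[\rho',r',\theta']$. For large $k$, the distance in $\Cone(\R)$ from $[r',\theta']$ to $[r,\theta+\tau_k]$ is $r+r'$. Hence
\[
\lim_kd(w,z_k)^2=\rho^2+\rho'^2-2\rho\rho'c(r+r')\ge\rho^2+\rho'^2-2\rho\rho'\cos r\ge\rho^2\sin^2r .
\]
Equality holds throughout for $w=[\rho\cos r,0,0]$.
\end{proof}

\begin{lemma}\label{arc}
The barycenter $b(\nu)=[\rho_*,r_*,\theta_*]$ satisfies $\rho_*>0$ and $r_*<\pi/2$.
\end{lemma}

\begin{proof}
We have $\int d([\rho,r,\theta],y)^2\,d\nu(y)=1+\rho^2-2\rho\,g(r,\theta)$, where
\[
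g(r,\theta)=\int_0^1h\big(Q(r,\theta,s)\big)\,ds,\qquad h(t)=c(\sqrt t),
\]
and
\[
Q(r,\theta,s)=r^2+\frac{\pi^2}4-\pi r\,c(|\theta-s|)
\]
is the squared distance from $[r,\theta]$ to $[\pi/2,s]$. At $(r,\theta)=(\pi/2,1/2)$ we have $\sqrt Q\le\pi/4$ for all $s\in[0,1]$, so $g>0$ there. The minimum of $1+\rho^2-2\rho g$ is therefore less than $1$. It follows that $\rho_*>0$, that $g(r_*,\theta_*)>0$, and that $(r_*,\theta_*)$ maximizes $g$.

The function $h$ is $C^1$ on $[0,\infty)$, with $h'<0$ on $[0,\pi^2)$ and $h'=0$ on $[\pi^2,\infty)$. Suppose that $r_*\ge\pi/2$. Then
\[
\partial_rg(r_*,\theta_*)=\int_0^1h'\big(Q(r_*,\theta_*,s)\big)\,\big(2r_*-\pi c(|\theta_*-s|)\big)\,ds .
\]
The second factor is positive for $s\ne\theta_*$. The first factor is nonpositive, and it is negative on a set of positive measure because $g(r_*,\theta_*)>0$. So $\partial_rg(r_*,\theta_*)<0$, which contradicts maximality.
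\end{proof}

\paragraph{The map.}
The orbit will move along $\xi$, slowing down sharply at each integer. Let $M_k=(k!)^2$, $t_0=0$ and $t_{k+1}=t_k+M_k$. Define
\[
\theta_{t_k+i}=k+\frac i{M_k}\qquad(k\in\N,\ 0\le i<M_k).
\]
The increments $\theta_{n+1}-\theta_n$ are positive and nonincreasing, $\theta_0=0$, $\theta_1=1$, and $\theta_n\to\infty$. Define $\psi:\R\to\R$ by $\psi(\theta)=\theta+1$ for $\theta\le0$, by $\psi(\theta_n)=\theta_{n+1}$, and by affine interpolation between the $\theta_n$. All slopes lie in $(0,1]$. Hence
\[
T[\rho,r,\theta]=[\rho,r,\psi(\theta)]
\]
is a nonexpansive map of $H$. It fixes the apex. For $x=\xi(0)$ we have $T^nx=\xi(\theta_n)=R_{\theta_n}x$. By Lemma \ref{center}, applied to each subsequence, the orbit converges weakly to the apex.

\paragraph{Two subsequences of barycenters.}
Let $\nu_n=\frac1n\sum_{i<n}\delta_{T^ix}$, so that $\sigma_n=b(\nu_n)$. All measures below are supported on the curve $\xi$, which has diameter at most $2$. For $k\ge1$ let $L_k=M_k/k=kM_{k-1}$. Induction gives $t_k\le2M_{k-1}$, so
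\[
\frac{t_k}{L_k}\le\frac2k,\qquad\frac{L_k}{M_k}=\frac1k .
\]

First take $n=t_k+L_k$. Apart from mass at most $2/k$, the measure $\nu_n$ is supported within distance $\pi/(2k)$ of $\xi(k)=R_kx$. Hence $d(\sigma_{t_k+L_k},R_kx)\to0$. By Lemma \ref{center}, the asymptotic center of $(\sigma_{t_k+L_k})$ is the apex.

Now take $n=t_{k+1}$. Apart from mass at most $2/k^2$, the measure $\nu_n$ is equidistributed on the points $\xi(k+i/M_k)$, $0\le i<M_k$. Hence $W_1(\nu_{t_{k+1}},(R_k)_*\nu)\to0$, and so $d(\sigma_{t_{k+1}},R_kb(\nu))\to0$. By Lemmas \ref{center} and \ref{arc}, the asymptotic center of $(\sigma_{t_{k+1}})$ is $[\rho_*\cos r_*,0,0]$, and $\rho_*\cos r_*>0$.

Two subsequences of $(\sigma_n)$ thus have different asymptotic centers, so $(\sigma_n)$ does not converge weakly. This proves Theorem \ref{C}. \qed

\medskip
The map $T$ preserves the closed unit ball about the apex. So the ergodic theorem also fails for self-maps of bounded Hadamard spaces.

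\end{document}
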